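\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\large\bf On desingularization of moving vortices for the lake equations\\
over exponentially long times}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
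\end{center}

\begin{abstract}
We desingularize the motion of $N$ interacting vortices of arbitrary signs in a lake. When the depth is analytic, we construct smooth solutions whose vorticity stays in $N$ discs of radius $O(\e)$ and keeps its profile for a time $\exp(\e^{-c})$, unless the vortices approach each other or the shore. The centers obey Richardson's law, completed by its terms of order one. No stability, periodicity or non-resonance is required of the vortex motion. When the depth is only smooth, the time exceeds every power of $1/\e$. The planar Euler equations and coaxial vortex rings are included. We also prove the same law, with confinement of the whole support, for all bounded and nearly circular initial vortices over algebraically long times.

\textbf{Keywords:} Lake equations; Euler equations; Desingularization; Richardson's law; Slow manifold; Adiabatic invariant
\end{abstract}

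\section{Introduction}
The depth-averaged velocity $\mathbf v$ of an ideal fluid in a basin with horizontal section $D\subset\R^2$ and depth $b>0$ is governed by the lake equations
\begin{equation}\label{lake}
\dv(b\mathbf v)=0,\qquad \partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P\quad\text{in }D,\qquad b\mathbf v\cdot\mathbf n=0\quad\text{on }\partial D.
\end{equation}
For $b\equiv1$ these are the planar Euler equations. For $b=x_1$ on a half-plane they describe axisymmetric Euler flows without swirl. Write $x^\perp=(x_2,-x_1)$ and $d\nu=b\,dx$. The potential vorticity $\zeta=b^{-1}\operatorname{curl}\mathbf v$ satisfies
\begin{equation}\label{vort}
\partial_t\zeta+\mathbf v\cdot\nabla\zeta=0,\qquad \mathbf v=b^{-1}\nabla^\perp\mathcal K\zeta,\qquad \mathcal K\zeta(x)=\int_DG(x,x')\zeta(x')\,d\nu(x'),
\end{equation}
where $G$ is the Green function of $-\dv(b^{-1}\nabla\,\cdot\,)$. We are interested in solutions made of $N$ vortices of small size $\e$, and we put $L=\ln(1/\e)$.

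Steady solutions of this kind were obtained by de Valeriola and Van Schaftingen \cite{DV}, Dekeyser \cite{De}, and Cao, Zhan and Zou \cite{CZZ}. The vortices of \cite{CZZ} sit at the deepest points of the lake. A vortex placed on a slope has to move, and Richardson \cite{Ri} found by matched asymptotics that it follows a depth contour with speed of order $L$. This leading term was justified by Dekeyser and Van Schaftingen \cite{DVS} for one vortex, and by Hientzsch, Lacave and Miot \cite{HLM} for several vortices on disjoint contours. Both results concern times $O(1/L)$, which are too short for the vortices to feel each other or the shore. In \cite{HLM} the support is confined across the contours but not along them, and the next term of the law is raised as an open problem.

More is known for constant depth. Concentrated vortices follow the point vortex system on bounded time intervals \cite{MP}, and up to times of order $L$ \cite{BuM}. D\'avila, del Pino, Musso and Wei \cite{DDMW} constructed smooth solutions with a precise description of the cores on bounded intervals. For general vortex motions, the longest time we know of is $\e^{-1}L^{-1/2}$, reached by Meyer \cite{Me} for nearly circular cores. Results for all time rely on special motions. Examples are periodic orbits, treated for patches by KAM methods \cite{HHM,GHH}, vortex pairs that separate \cite{DDMP}, vortices trapped near an extremum of the Kirchhoff--Routh function \cite{CW}, and a single vortex ring \cite{GJZ}. The last two works localize most of the circulation, and not the support.

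Our aim is to desingularize \emph{every} motion of separated vortices, in a general lake, over exponentially long times. We work in any of three settings:
\begin{itemize}
\item $D$ is bounded, smooth and simply connected, and $b=b_0\varphi^a$, where $a\ge0$, $b_0\in C^\infty(\bar D)$ is positive and $\varphi$ is a smooth defining function of $D$;
\item $D=\R^2$ and $b\equiv1$;
\item $D=(0,\infty)\times\R$ and $b=x_1$.
\end{itemize}
In each of them a bounded datum with compact support in $D$ generates a unique global solution of \eqref{vort}. It is transported by the flow, it is smooth if the datum is, and it conserves $E(\zeta)=\frac12\int\zeta\,\mathcal K\zeta\,d\nu$; see \cite{BM,HLM,MB,UY}. We fix an open set $D_0$ with compact closure in $D$. In the third setting $D_0$ may also be a strip $(r_-,r_+)\times\R$ with $0<r_-<r_+<\infty$.

Conjugation by $b^{1/2}$ reduces $-\dv(b^{-1}\nabla\,\cdot\,)$ to $-\Delta+b^{1/2}\Delta b^{-1/2}$. Hadamard's construction of a fundamental solution (see \cite[Chapter 5]{Ga}) and interior elliptic regularity therefore give
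\begin{equation}\label{green}
G(x,x')=A(x,x')\ln\frac1{|x-x'|}+B(x,x'),\qquad A(x,x)=\frac{b(x)}{2\pi},
\end{equation}
with $A$ and $B$ smooth and symmetric. If $b$ is analytic in $D$, they can be taken analytic near the diagonal, and $G$ is analytic off the diagonal. After a cut-off, $A$ and $B$ are then Gevrey functions, uniformly near $D_0\times D_0$. Here $F$ is called Gevrey if $|D^kF|\le C^{k+1}k!^{\,s}$ for some $C,s$ and all $k$.

The cores are described by profiles $\xi_1,\dots,\xi_N$ on $\R^2$. Let $B_r$ be the disc of radius $r$ about the origin. We use the following assumptions.
\begin{itemize}
\item[(H1)] $\xi_i$ has a constant sign $s_i\in\{\pm1\}$, $|\xi_i|\le C_0$, $\supp\xi_i\subset\bar B_1$, and $\int\xi_i=\kappa_i\ne0$.
\item[(H2)] $\xi_i$ is smooth and radial, and $|\xi_i|$ is a nonincreasing function of the radius.
\end{itemize}
Put $e(\xi)=\frac1{4\pi}\iint\ln\frac1{|y-y'|}\,\xi(y)\xi(y')\,dy\,dy'$. For $X=(X_1,\dots,X_N)$ we write $b_i=b(X_i)$ and define
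\begin{equation}\label{W}
W_\e(X)=\sum_i\Big(\frac{\kappa_i^2b_i}{4\pi}\ln\frac{\sqrt{b_i}}{\e}+b_i\,e(\xi_i)+\frac{\kappa_i^2}2B(X_i,X_i)\Big)+\sum_{i<j}\kappa_i\kappa_jG(X_i,X_j).
\end{equation}
The law of motion will be $\dot X=U_\e(X)$, where
\begin{equation}\label{law}
U_{\e,i}(X)=\frac{\nabla^\perp_{X_i}W_\e(X)}{\kappa_ib_i}.
\end{equation}
Its leading term is Richardson's velocity $\frac{\kappa_iL}{4\pi}\nabla^\perp\ln b(X_i)$. For $b\equiv1$ it is the Kirchhoff--Routh system. Given $c>0$, set
\[
\U=\{X\in D_0^N:\ |X_i-X_j|>\e^c\text{ for }i\ne j\},\qquad
\Delta_r(X)=\bigcup_i\big\{x:\ |x-X_i|<r\e b_i^{-1/2}\big\}.
\]

\begin{definition}
A track of horizon $T$ is a $C^1$ curve $X:[0,T_*)\to\U$, with $0<T_*\le T$, such that either $T_*=T$ or $\dist(X(t),\partial\U)\to0$ as $t\to T_*$. The track is complete if $T_*=T$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm1}
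Let $\xi_1,\dots,\xi_N$ satisfy (H1)--(H2), and let $\gamma\in(0,1)$. There is $c>0$ with the following property. Put
\[
T=\exp(\e^{-c})
\]
if $b$ is analytic in $D$ and the profiles are Gevrey. Otherwise put $T=\e^{-k}$, with $k\ge1$ arbitrary and fixed. Then for all sufficiently small $\e>0$ there are a smooth family $\{\zeta_X\}_{X\in\U}\subset C_c^\infty(D)$ and a smooth vector field $V_\e$ on $\U$ such that:
\begin{itemize}
\item[(i)] $\zeta_X$ is supported in $\Delta_{1+\e^\gamma}(X)$, its $i$-th vortex has circulation $\kappa_i$, and
\[
\big|\e^2\zeta_X(X_i+\e b_i^{-1/2}y)-\xi_i(y)\big|\le\e^\gamma\qquad\text{for }|y|\le2.
\]
\item[(ii)] $\|V_\e-U_\e\|_{C^1(\U)}\le\e^\gamma$.
\item[(iii)] Let $X^0\in\U$, and let $\zeta$ solve \eqref{vort} with a datum $\zeta_0\in C_c^\infty(\Delta_{3/2}(X^0))$ such that $\|\zeta_0-\zeta_{X^0}\|_{H^3}\le T^{-400}$. Then there is a track of horizon $T$, starting at $X^0$, along which
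\[
\supp\zeta(t)\subset\Delta_2(X(t)),\qquad \|\zeta(t)-\zeta_{X(t)}\|_{C^1}+|\dot X(t)-V_\e(X(t))|\le T^{-1},
\]
and $|W_\e(X(t))-W_\e(X^0)|\le\e^\gamma$.
\end{itemize}
\end{theorem}

No value of $\e$ or $X^0$ is excluded, and the vortex motion may be unstable or chaotic. This is why the conclusion is a differential inequality for $X(t)$, and not a comparison with one fixed trajectory. The exponential time applies to the Euler equations in the plane, in every smooth simply connected bounded domain, and for coaxial rings. To our knowledge the theorem is new in these cases as well.

The data in Theorem \ref{thm1} are carefully prepared. Our second result needs no preparation and no regularity, at the price of a shorter time. A star denotes symmetric decreasing rearrangement.

\begin{theorem}\label{thm2}
Fix $0<\gamma_1<\gamma_2\le1/4$, $C_0>0$ and $\kappa_1,\dots,\kappa_N\neq0$. There are $c,C>0$ such that the following holds for all sufficiently small $\e>0$. Let the profiles, which may depend on $\e$, satisfy (H1) and
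\begin{equation}\label{deficit}
e(|\xi_i|^*)-e(\xi_i)\le\e^{3\gamma_2}.
\end{equation}
Let $X^0\in\U$ with $\dist(X^0,\partial\U)\ge\e^{1/2}$. Let $\zeta=\sum\zeta_i$ solve \eqref{vort}, where $\zeta_i$ is transported from
\[
\zeta_i(0,x)=\e^{-2}\xi_i\big(b(X_i^0)^{1/2}(x-X_i^0)/\e\big).
\]
Then there is a track of horizon $T=\e^{-\gamma_1}$, with $|X(0)-X^0|\le C\e$, along which:
\begin{itemize}
\item[(i)] $|x-X_i(t)|\le C\e^{\gamma_2}$ on $\supp\zeta_i(t)$, and $\int|x-X_i(t)|\,|\zeta_i(t)|\,d\nu\le C\e^{4\gamma_2}$;
\item[(ii)] $|\dot X(t)-U_\e(X(t))|+|W_\e(X(t))-W_\e(X^0)|\le\e^{3\gamma_2}$.
\end{itemize}
\end{theorem}

Circular patches, and all radially monotone profiles, satisfy \eqref{deficit} trivially. For nearly circular data, Theorem \ref{thm2} thus gives the terms of order one in Richardson's law and confines the support in both directions. Several vortices may lie on the same contour.

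In many situations the conservation laws keep the track away from $\partial\U$.

\begin{theorem}\label{thm3}
Let $X^0\in D^N$ be a fixed configuration of distinct points, and assume one of the following.
\begin{itemize}
\item[(a)] The connected component $\mathcal C$ through $X^0$ of the level set of $\sum\kappa_i^2b(X_i)$ in $D^N$ is compact and contains no collision.
\item[(b)] $D$ is bounded, $b\equiv1$, and either $N=1$, or $N=2$ and $\kappa_1\kappa_2<0$.
\end{itemize}
Then, for a suitable $D_0$ and small $\e$, the tracks in Theorems \ref{thm1} and \ref{thm2} are complete. In case (a), $\sup_{t<T}\dist(X(t),\mathcal C)\to0$ as $\e\to0$.
\end{theorem}

Case (a) covers one vortex on any compact depth contour. It also covers vortices of any signs placed near distinct strict local maxima of $b$. Our last result concerns leapfrogging rings.

\begin{theorem}\label{thm4}
Let $b=x_1$, $D_0=(\frac12,2)\times\R$, $N=2$ and $\xi_1=\xi_2\ge0$. Suppose that $b(X_1^0)^2+b(X_2^0)^2=2$ and $X_1^0-X_2^0=L^{-1/2}Z^0$, with $Z^0\ne0$ fixed. Then for small $\e$ the tracks in Theorems \ref{thm1} and \ref{thm2} are complete, and $X_1-X_2$ winds at least $c'LT$ times around the origin, with $c'>0$ independent of $\e$.
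\end{theorem}

Smooth rings can therefore pass through each other exponentially many times, for every small $\e$. A fixed number of passages was obtained in \cite{DDMW2}. Periodic leapfrogging was obtained in \cite{GHH} for patches, for a set of parameters of asymptotically full measure.

We now describe the proofs. Around each vortex we use measure-preserving coordinates that depend on $X$. For Theorem \ref{thm1} we correct these coordinates until the stream function, seen in the moving frame, is radial up to an exponentially small error. This produces a slow manifold in the sense of \cite{Mac}. The use of a number of steps that grows as $\e\to0$ follows Neishtadt \cite{Nei} (see also \cite{BGG}), and corrections of finite order to vortex cores appear in \cite{Gal,DDMW}.

The main difficulty is to show that true solutions stay near this manifold. The energy changes slowly with $X$, so the Kelvin--Arnold argument \cite{Ar} alone leaves room for exponential growth. The frequencies of a core fill intervals, so non-resonance conditions are not available. However, each core is an energy maximizer whatever its sign, and this opens a gap between the positive and the negative frequencies. We decouple these two groups by a Riccati equation, in the spirit of Nenciu's adiabatic theory \cite{Nen}. The result is an almost conserved norm of order $-1/2$ in the angle, which limits the linearized flow to polynomial growth.

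For Theorem \ref{thm2} we show that the rescaled energy of each core is separately an adiabatic invariant. The support is then confined by the moment method of \cite{ISG}. Two ideas in this part are taken from Meyer \cite{Me}: the control of the outlying mass by the energy deficit, and a distance adapted to the point vortex streamlines.

Sections 2 and 3 contain the proofs of Theorems \ref{thm1} and \ref{thm2}. Theorems \ref{thm3} and \ref{thm4} are deduced in Section 4.

\section{Proof of Theorem \ref{thm1}}
We first set up the coordinates. We then construct the family $\zeta_X$, study the linearized flow around it, and close the nonlinear estimates.

\subsection{Notation and norms}
For $x^0\in D_0$, let $\Psi_{x^0}$ be the local inverse of
\[
x\longmapsto\Big(b(x^0)^{1/2}(x_1-x_1^0),\ \ b(x^0)^{-1/2}\int_{x_2^0}^{x_2}b(x_1,t)\,dt\Big).
\]
It is defined on a fixed disc about $0$, and it is smooth in all variables (analytic if $b$ is). It satisfies $\Psi_{x^0}(0)=x^0$, $D\Psi_{x^0}(0)=b(x^0)^{-1/2}I$, and it pulls $\nu$ back to Lebesgue measure.

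Let $(r,\theta)$ be polar coordinates for $y\in\R^2$, and let $\Pi F$ be $F$ minus its angular mean. Put $\{F,F'\}=\nabla^\perp F\cdot\nabla F'$. If $F$ is radial, then
\begin{equation}\label{radial}
\{F,\cdot\}=-\frac{\partial_rF}r\,\partial_\theta,\qquad \frac{\partial_rF}r(y)=\int_0^1\Delta F(ty)\,t\,dt.
\end{equation}
Let $\NN$ be convolution with $-\frac1{2\pi}\ln|y|$, and set
\[
\phi_i=\NN\xi_i,\qquad \Omega_i=-s_i\,\partial_r\phi_i/r>0,\qquad w_i=-s_i\,\partial_r\xi_i/r\ge0.
\]
By \eqref{radial} these functions are smooth, and they are Gevrey if $\xi_i$ is.

We use two large parameters. The first is $\lambda=\e^{-\sigma}$, where $\sigma>0$ is small and depends only on $\gamma$. The second is an integer $M\le\lambda$. In the analytic case $M=\lfloor\e^{-c}\rfloor$. In the smooth case $M$ is fixed and large in terms of $k$. For $m\le M$ and a smooth map $F$ with values in a Banach space, define
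\[
[F]_m=\sum_{l=1}^m\frac{\sup|D^lF|}{l!\,\lambda^l},\qquad \|F\|_m=\sup|F|+[F]_m .
\]
The variables are $X\in\U$, and possibly $y,y'\in\bar B_5$ and an angle. Their product space carries the maximum of the Euclidean norms of the factors, and $|D^lF|$ is the norm of a multilinear map. The formulas of Leibniz and Fa\`a di Bruno give
\begin{equation}\label{alg}
\|FF'\|_m\le\|F\|_m\|F'\|_m,\quad \|DF\|_{m-1}\le\lambda^2\|F\|_m,\quad
\|F\circ\Phi\|_m\le\sum_{l=0}^m\frac{\sup|D^lF|}{l!}[\Phi]_m^l .
\end{equation}
We use three consequences without further mention.
\begin{itemize}
\item Composition with an affine map whose linear part has norm at most $1$ does not increase $\|\cdot\|_m$.
\item Composition with $\id+u$ increases it by a factor at most $(1+\lambda\|u\|_m)^m\le3$, provided $\lambda^2\|u\|_m\le1$.
\item If $F$ is pointwise invertible and $[F]_m\sup|F^{-1}|\le\frac12$, then $\|F^{-1}\|_m\le2\sup|F^{-1}|$.
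\end{itemize}

We call \emph{data} the functions $b^{\pm1/2}$, $\ln b$, $A$, $B$, $\Psi$, $\xi_i$, $\phi_i$, $\Omega_i^{\pm1}$, $w_i$, the restriction of $G$ to $|x-x'|\ge\e^c/2$, and radial Gevrey cut-offs that pass from $1$ to $0$ over a distance $1/M$. We choose $c$ small in terms of $\sigma$ and the Gevrey order. Since $l!\le M^l$ for $l\le M$, all data then satisfy
\begin{equation}\label{data}
\sup|D^lF|\le l!\,\lambda^{l/2}\qquad(1\le l\le M)
\end{equation}
for small $\e$. In the smooth case this holds because $M$ is fixed.

When an index $m$ has been specified, we write
\[
F=\OO(\delta)\qquad\text{if}\qquad\|F\|_{m-C}\le\lambda^C\delta .
\]
Here, and in every exponent of $\lambda$, $C$ is an \emph{absolute} constant. It does not depend on $\e$, $\sigma$, $M$, $m$, or the stage of an iteration. Multiplicative constants may depend on the lake, on $D_0$ and on the profiles. They are absorbed by $\lambda$, as is $L$. Only finitely many exponents occur, so we can fix $\sigma$ such that each $\lambda^C$ is $o(\e^{-1/10})$ and $o(\e^{\gamma-1})$. By \eqref{alg} and \eqref{data}, if $F$ is a datum, or a derivative of a datum of bounded order, then $F\circ\Phi=\OO(1)$ whenever $[\Phi]_m\le C/\lambda$.

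\subsection{Moving coordinates}
Let $S_i(X,\cdot)$ be area-preserving diffeomorphisms of $\R^2$, smooth in $X\in\U$ and equal to the identity outside $B_5$. Put
\[
\Xi_i(X,y)=\Psi_{X_i}(\e S_i(X,y)).
\]
Greek indices label the $2N$ coordinates of $X$ and are summed when repeated. We write $\alpha=(j,l)$ for the $l$-th coordinate of $X_j$. For every $X$, the map $\Xi_i$ pulls $\nu$ back to $\e^2dy$. Hence $(D_y\Xi_i)^{-1}\partial_\alpha\Xi_i$ is divergence free, and we can define $a_\alpha=(a_{\alpha,i})_i$ by
\begin{equation}\label{defa}
\nabla^\perp a_{\alpha,i}=\e^2(D_y\Xi_i)^{-1}\partial_\alpha\Xi_i,\qquad a_{\alpha,i}(X,0)=0.
\end{equation}
Products and brackets of $N$-tuples are taken componentwise, and $\la F,F'\ra=\sum_i\int F_iF_i'\,dy$. For $q=(q_i)_i$, set
\begin{gather*}
(Kq)_i(y)=\sum_j\int G(\Xi_i(y),\Xi_j(y'))\,q_j(y')\,dy',\qquad H(X,q)=\tfrac12\la Kq,q\ra,\\
\Sigma_{\alpha\beta}(q)=\e^{-2}\la\{a_\alpha,a_\beta\},q\ra,\qquad J_{\alpha\beta}(q)=\Sigma_{\alpha\beta}(q)+\la\partial_\beta a_\alpha,q\ra .
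\end{gather*}
Let $J^0$ be the block diagonal matrix with blocks $\kappa_ib_i\big(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\big)$. Then \eqref{law} reads $J^0U_\e=\nabla W_\e$.

\begin{lemma}\label{lemid}
For every $Z\in\R^{2N}$,
\begin{equation}\label{id1}
\e^{-2}\la\{Kq-Z^\beta a_\beta,a_\alpha\},q\ra=\Sigma_{\alpha\beta}(q)Z^\beta-\partial_\alpha H(X,q).
\end{equation}
Moreover,
\begin{equation}\label{flat}
\partial_\beta a_\alpha+\e^{-2}\{a_\alpha,a_\beta\}-\partial_\alpha a_\beta\quad\text{does not depend on }y.
\end{equation}
Let $X(t)$ be a $C^1$ curve, and let $\zeta$ be a solution of \eqref{vort} supported in the images of the charts. Put $q_i(t,y)=\e^2\zeta(t,\Xi_i(X(t),y))$. Then $E(\zeta)=H(X,q)$ and
\begin{gather}
\e^2\partial_tq+\{h,q\}=0,\qquad h=Kq-\dot X^\alpha a_\alpha,\label{eqq}\\
\frac d{dt}\la a_\alpha,q\ra=J_{\alpha\beta}(q)\dot X^\beta-\partial_\alpha H(X,q).\label{mom}
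\end{gather}
For fixed $\zeta$, the Jacobian matrix of $X\mapsto(\la a_\alpha,q\ra)_\alpha$ is $J(q)$.
\end{lemma}

\begin{proof}
For a function $F$ on $D$, \eqref{defa} gives $\partial_\alpha(F\circ\Xi_i)=\e^{-2}\{a_{\alpha,i},F\circ\Xi_i\}$. Applied to the symmetric kernel $G$, this yields $\partial_\alpha H=\e^{-2}\la\{a_\alpha,Kq\},q\ra$, which is \eqref{id1}. Equality of the mixed derivatives of $F\circ\Xi_i$ and the Jacobi identity give \eqref{flat}.

The velocity $\mathbf v$ pulls back to $\e^{-2}\nabla^\perp Kq$, and the frame moves with velocity $\e^{-2}\dot X^\alpha\nabla^\perp a_\alpha$. This proves \eqref{eqq}. Testing \eqref{eqq} with $a_\alpha$ and using \eqref{id1} gives \eqref{mom}. For fixed $\zeta$ we have $\partial_\beta q=\e^{-2}\{a_\beta,q\}$, and the last claim follows.
\end{proof}

A \emph{remainder of size} $\delta_0$ is a matrix integral operator $\mathsf R$, depending on $X$, whose kernels are
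\[
r_{ii}=r_i'(X,y,y')\ln|y-y'|+r_i''\big(X,y,y',\arg(y-y')\big),\qquad r_{ij}=r_{ij}(X,y,y')\quad(i\neq j),
\]
where $r_i'$, $r_i''$ and $r_{ij}$ ($i\ne j$) are smooth and $\OO(\delta_0)$. Such an operator has the following properties.
\begin{itemize}
\item[(R1)] If $u=\OO(1)$ is supported in $\bar B_2$, then $\mathsf Ru=\OO(\delta_0)$. To see this, take $y-y'$ as the variable of integration.
\item[(R2)] As functions of $X$ with values in operators on $L^2(B_5)^N$, $\mathsf R=\OO(\delta_0)$ in the Hilbert--Schmidt norm and $\nabla\mathsf R=\OO(\delta_0)$ in the operator norm. Indeed, the singularities are $\ln|y-y'|$ and $|y-y'|^{-1}$.
\item[(R3)] With $s=(s_i)_i$, the commutator $[s\partial_\theta,\mathsf R]$ is again a remainder of size $\delta_0$. Its kernels are $(s_i\partial_\theta+s_j\partial_{\theta'})r_{ij}$, and a simultaneous rotation fixes $|y-y'|$ and shifts $\arg(y-y')$.
\end{itemize}

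\begin{lemma}\label{lemexp}
Suppose $\|S_i-\id\|_m\le\delta_0$, where $\e\le\delta_0\le\e^{1/2}$. Then
\begin{gather}
(Kq)_i=b_i\NN q_i+\sum_jc_{ij}\int q_j+(\mathsf Rq)_i,\label{expK}\\
a_{(j,l),i}=\e\big(\mathbf 1_{i=j}\,b_i^{1/2}(y^\perp)_l+\OO(\delta_0)\big).\label{expa}
\end{gather}
Here $\mathsf R$ is a remainder of size $\delta_0$, $c_{ii}=\frac{b_i}{2\pi}\ln\frac{\sqrt{b_i}}\e+B(X_i,X_i)$, and $c_{ij}=G(X_i,X_j)$ for $i\ne j$.
\end{lemma}

\begin{proof}
Taylor's formula with integral remainder gives
\[
\Xi_i=X_i+\OO(\e),\qquad D_y\Xi_i=\e b_i^{-1/2}(I+\OO(\delta_0)).
\]
Integrating \eqref{defa} along rays gives \eqref{expa}. Integrating $D_y\Xi_i$ along segments gives
\[
\Xi_i(y)-\Xi_i(y')=\e b_i^{-1/2}(I+\Theta)(y-y'),\qquad\Theta(X,y,y')=\OO(\delta_0).
\]
Therefore
\[
\ln|\Xi_i(y)-\Xi_i(y')|=\ln(\e b_i^{-1/2})+\ln|y-y'|+\ln\Big|(I+\Theta)\frac{y-y'}{|y-y'|}\Big|.
\]
By the power series of the logarithm, the last term is $\OO(\delta_0)$ as a function of $X$, $y$, $y'$ and the angle. Replacing $(\Xi_i(y),\Xi_j(y'))$ by $(X_i,X_j)$ changes $A$ and $B$, and also $G$ when $i\ne j$, by $\OO(\e)$. Now \eqref{expK} follows from \eqref{green}.
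\end{proof}

\subsection{An almost invariant family}
Let $\HH_i$ be the space of functions in $L^2(w_i\,dy)$ with zero angular mean, and put
\[
\A_ig=\Omega_ig-\NN(w_ig).
\]
The positivity in the next lemma is the classical fact that a monotone vortex maximizes the energy.

\begin{lemma}\label{lemA}
$\A_i$ is bounded, symmetric and nonnegative on $\HH_i$. Its kernel is spanned by $y_1,y_2$, and it is coercive on their orthogonal complement.

Let $4\le r_0\le5$, and let $f$ be smooth on $\U\times\bar B_{r_0}$ with zero angular mean. Then there are a smooth $g$ with zero angular mean and $\ell(X)\in\R^2$ such that
\[
\A_ig+\ell\cdot y^\perp=f\quad\text{on }\bar B_{r_0},\qquad \|g\|_m+\|\ell\|_m\le C\|f\|_m .
\]
\end{lemma}

\begin{proof}
On the angular mode $n\ne0$, $\NN$ has the kernel $k_n=\frac1{2|n|}\big(\frac{\min(r,r')}{\max(r,r')}\big)^{|n|}$ with respect to $r'dr'$. Differentiating $\phi_i=\NN\xi_i$ gives $\A_iy_l=0$. Hence, for $g=r\,u(r)e^{\pm\ii\theta}$,
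\[
(\A_ig,g)_{\HH_i}=\pi\iint k_1\,w_i(r)w_i(r')\,r^2r'^2\,|u(r)-u(r')|^2\,dr\,dr'.
\]
This is nonnegative, and it vanishes only when $u$ is constant $w_i$-almost everywhere. For $|n|\ge2$ we have $0\le k_n\le k_1/2$, so the case $n=1$ gives $\A_i\ge\Omega_i/2$ on these modes. Since $g\mapsto\NN(w_ig)$ is compact and $\inf_{B_1}\Omega_i>0$, the first part follows.

Choose $\ell$ so that $f-\ell\cdot y^\perp$ is orthogonal to the kernel, and solve in $\HH_i$ with $g$ orthogonal to the kernel. Then define $g$ on all of $\bar B_{r_0}$ by
\[
g=\Omega_i^{-1}\big(f-\ell\cdot y^\perp+\NN(w_ig)\big).
\]
Elliptic regularity shows that $g$ is smooth. The map $f\mapsto(g,\ell)$ is linear, independent of $X$, and bounded for the supremum norms. This controls $\ell$ and the pure $X$-derivatives of $g$. Whenever a $y$-derivative is present, we let one of them fall on the kernel of $\NN$. This gives
\[
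\sup|D^l\NN(w_ig)|\le C\sup|D_X^lg|+Cl\sup|D^{l-1}(w_ig)|.
\]
Summing over $l$, we get $\|g\|_m\le C\|f\|_m+C\lambda^{-1}\|g\|_m$, and the last term is absorbed.
\end{proof}

\begin{lemma}\label{lemslow}
There are an absolute constant $c_0>0$, maps $S_i$ and a vector field $V$ on $\U$ with the following properties. For $m=\lfloor M/2\rfloor$,
\[
\|S_i-\id\|_m+\e\|V\|_m\le\lambda^C\e,
\]
and $h^0:=K\xi-V^\alpha a_\alpha$ satisfies $\|\Pi h^0\|_m\le\e^{c_0M}$ on $\U\times\bar B_4$.
\end{lemma}

\begin{proof}
We describe one step of an iteration. Put $\delta_0=\e^{1/2}$. Suppose that, for some $m$ and some $r_0\in[4,5]$, we have $\|S_i-\id\|_m+\e\|V\|_m\le\delta_0$, and that $f=\Pi h^0$ satisfies $\|f\|_m\le\delta\le\delta_0$ on $\U\times\bar B_{r_0}$. Lemma \ref{lemA} provides $g_i=\OO(\delta)$ and $v_i=\OO(\delta/\e)$ with
\begin{equation}\label{homol}
s_ib_i\A_ig_i+\e b_i^{1/2}v_i\cdot y^\perp=f_i\quad\text{on }\bar B_{r_0}.
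\end{equation}
Let $\chi_i$ be the product of $\frac1{2\pi}\int_0^{2\pi}\vartheta\,g_i(e^{\ii\vartheta}y)\,d\vartheta$ with a radial cut-off that is supported in $\bar B_{r_0}$ and equals $1$ on $B_{r_0-1/M}$. Then $\chi_i=\OO(\delta)$, and $\partial_\theta\chi_i=g_i$ on $B_{r_0-1/M}$.

Let $\Phi_i^t$ be the flow of $\nabla^\perp\chi_i$. The integral equation of the flow and a continuity argument give $\Phi_i^t=\id+\OO(\delta)$ for $|t|\le1$. Set
\[
S_i'=S_i\circ\Phi_i^1,\qquad V'=V+v,
\]
and mark the new objects with a prime. Then $S'-S$ and $\e(V'-V)$ are $\OO(\delta)$.

A change of variables gives $K'\xi=[K(\xi\circ\Phi^{-1})]\circ\Phi^1$. We expand both compositions by
\[
F\circ\Phi^{\pm1}=F\pm\{\chi,F\}+\int_0^1(1-t)\{\chi,\{\chi,F\}\}\circ\Phi^{\pm t}\,dt .
\]
Using \eqref{expK} and \eqref{radial}, we obtain
\[
(K'\xi-K\xi)_i=\big(\{\chi,K\xi\}-K\{\chi,\xi\}\big)_i+\OO(\delta^2)=-s_ib_i\A_i\partial_\theta\chi_i+\OO(\delta_0\delta).
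\]
By \eqref{defa}, $\nabla^\perp a_\alpha'=\nabla^\perp(a_\alpha\circ\Phi^1)+\e^2(D_y\Phi^1)^{-1}\partial_\alpha\Phi^1$. Hence $a'_\alpha-a_\alpha=\OO(\e\delta)$, and \eqref{expa} gives
\[
V'^\alpha a_{\alpha,i}'-V^\alpha a_{\alpha,i}=\e b_i^{1/2}v_i\cdot y^\perp+\OO(\delta_0\delta).
\]
By \eqref{homol}, the new residual is $f'=\OO(\delta_0\delta)$ on $B_{r_0-1/M}$. So one step replaces $\delta$ by $\e^{1/3}\delta$, lowers $m$ by an absolute constant, and lowers $r_0$ by $1/M$.

We start with $S=\id$, $V=0$, $m=M$ and $r_0=5$. Lemma \ref{lemexp} with $\delta_0=\e$ gives $f=\OO(\e)$. The increments of $S$ and $\e V$ are bounded by a geometric series with sum at most $\lambda^C\e\le\e^{1/2}$, so the hypothesis of the step is preserved. We can take $\lfloor M/C\rfloor$ steps while keeping $m\ge M/2$ and $r_0\ge4$.
\end{proof}

From now on $S$ and $V_\e:=V$ are those of Lemma \ref{lemslow}, and $m=\lfloor M/2\rfloor$. Lemma \ref{lemexp} then holds with errors $\OO(\e)$. Define
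\[
\zeta_X(\Xi_i(X,y))=\e^{-2}\xi_i(y),
\]
with $\zeta_X=0$ outside the charts. Let $f=\Pi h^0$, and let $\bar h=h^0-f$ be the radial part of $h^0$. By \eqref{radial} and Lemma \ref{lemexp},
\begin{equation}\label{Omt}
\{\bar h,\cdot\}=s\tilde\Omega\,\partial_\theta,\qquad \tilde\Omega_i=b_i\Omega_i+\OO(\e),
\end{equation}
where $\tilde\Omega_i$ is radial.

\begin{lemma}\label{lemV}
We have $H(X,\xi)=W_\e+\OO(\e)$, $\Sigma(\xi)=J^0+\OO(\e)$, $V=U_\e+\OO(\e)$, and
\begin{equation}\label{hamV}
\Sigma_{\alpha\beta}(\xi)V^\beta-\partial_\alpha H(X,\xi)=\OO(\e^{c_0M-1}).
\end{equation}
\end{lemma}

\begin{proof}
The first two statements follow from \eqref{expK} and \eqref{expa}. Since $\{\bar h,\xi\}=0$, we have $\la\{h^0,a_\alpha\},\xi\ra=\la\{f,a_\alpha\},\xi\ra$. Thus \eqref{id1} gives \eqref{hamV}. Together these yield $J^0V=\nabla W_\e+\OO(\e)$.
\end{proof}

\subsection{An adiabatic invariant}
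Let $\HH$ be the complexification of $\bigoplus_i\HH_i$, with scalar product $(\cdot,\cdot)$ and norm $|\cdot|_\HH$. Put $\hat a_\alpha=\e^{-1}\Pi a_\alpha$, and define a symmetric operator on $\HH$ by
\begin{equation}\label{defA}
\A g=\tilde\Omega g-\Pi K(wg)+\sum_\alpha\hat a_\alpha\la\hat a_\alpha,wg\ra .
\end{equation}
The last term removes the kernel due to translations. It will be harmless, because our perturbations will be almost orthogonal to the $a_\alpha$. By Lemma \ref{lemexp} and \eqref{Omt},
\[
\A=\A^0+\Omega'+\B,\qquad(\A^0g)_i=b_i\Big(\A_ig_i+\sum_ly_l\int y_l\,w_ig_i\Big).
\]
Here $\Omega'=\OO(\e)$ is multiplication by a radial function, and $\B g=\Pi\mathsf R(wg)$ for a remainder $\mathsf R$ of size $\e$. All three terms are symmetric. By Lemma \ref{lemA}, $C^{-1}\le\A^0\le C$.

The operator $\Lambda=-\ii s\partial_\theta$ is self-adjoint on $\HH$, with spectrum in $\mathbb Z\setminus\{0\}$. It commutes with $\A^0$ and $\Omega'$. Let $\HH_\pm$ be its positive and negative spectral subspaces. On $\HH_+\oplus\HH_-$ write
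\[
|\Lambda|^{1/2}\A|\Lambda|^{1/2}=\begin{pmatrix}P&Q\\Q^*&R\end{pmatrix},\qquad
|\Lambda|\A^0=\begin{pmatrix}P^0&0\\0&R^0\end{pmatrix}.
\]
By (R2), $|\Lambda|\B=\OO(\e)$ in operator norm. By symmetry and interpolation, the same holds for $|\Lambda|^{1/2}\B|\Lambda|^{1/2}$. Therefore
\begin{equation}\label{PR}
P-P^0\text{ and }R-R^0\text{ have the form }\ \Omega'|\Lambda|+\text{(a bounded operator that is $\OO(\e)$)}.
\end{equation}
Consider the block of $\B$ between the eigenvalues $-n<0$ and $n'>0$ of $\Lambda$. In $Q$ it is multiplied by $\sqrt{nn'}$, and in $[\Lambda,\B]$ by $n+n'\ge\sqrt{nn'}$. Hence (R2) and (R3) give
\begin{equation}\label{QHS}
Q=\OO(\e)\quad\text{in the Hilbert--Schmidt norm.}
\end{equation}

Let $\mathcal Y$ be the space of operators $Y:\HH_+\to\HH_-$ for which $|\Lambda|Y$ and $Y|\Lambda|$ are Hilbert--Schmidt.

\begin{lemma}\label{lemric}
After decreasing $c_0$, there is a smooth map $Y:\U\to\mathcal Y$ with $\|Y\|_{C^1}\le\lambda^C\e$ such that
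\[
\mathcal R(Y):=Q^*+RY+YP+YQY+\ii\e^2V^\alpha\partial_\alpha Y
\]
has Hilbert--Schmidt norm at most $\e^{c_0M}$ on $\U$.
\end{lemma}

\begin{proof}
Put $\mathcal SY=R^0Y+YP^0$. On the block of $Y$ from the eigenvalue $n'$ to the eigenvalue $-n$, $\mathcal S$ acts as $Y\mapsto n\A^0Y+n'Y\A^0$. This map is self-adjoint for the Hilbert--Schmidt product, with spectrum in $[C^{-1}(n+n'),C(n+n')]$. So $\mathcal S$ is an isomorphism from $\mathcal Y$ onto the Hilbert--Schmidt operators, uniformly in $X$. It depends on $X$ only through the $b_i$, and linearly, so $\|\mathcal S^{-1}\|_m\le C$. Moreover,
\begin{multline*}
\mathcal R(Y+Z)-\mathcal R(Y)-\mathcal SZ\\
=(R-R^0)Z+Z(P-P^0)+ZQY+YQZ+ZQZ+\ii\e^2V^\alpha\partial_\alpha Z .
\end{multline*}
Suppose that $\|Y\|_{m'}\le1$ and $\|\mathcal R(Y)\|_{m'}\le\delta\le1$ for some $m'\le m$, and take $Z=-\mathcal S^{-1}\mathcal R(Y)$. By \eqref{PR} and \eqref{QHS},
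\[
\|\mathcal R(Y+Z)\|_{m'-C}\le\lambda^C\e\delta\le\e^{1/2}\delta .
\]
Start from $Y=0$, for which $\mathcal R(0)=Q^*=\OO(\e)$, and take $\lfloor M/C\rfloor$ steps.
\end{proof}

For the rest of this section we put
\[
\tau=\e^{-3}T,\qquad\delta=\tau^{-100}.
\]
Then $\e^{c_0M}\le\delta$. In the smooth case this holds by the choice of $M$. In the analytic case it holds because $\e^{c_0M}=e^{-c_0ML}$ and $L\to\infty$. Note also that $\e^{-4}\le\tau\le T^4$ and $\lambda^C\e^{-2}T=o(\tau)$.

\begin{lemma}\label{lemlin}
Let $t_1\le T$, and let $X:[0,t_1]\to\U$ be a $C^1$ curve with $|\dot X-V(X)|\le\tau^{-10}$. Let $g$ be real, with zero angular mean, and $C^1$ in $t$ with values in smooth functions. If
\[
\e^2\partial_tg+s\partial_\theta\A(X(t))g=F_1,\qquad g(0)=0,
\]
then $\sup_t|g|_\HH\le\tau^2\sup_t|F_1|_\HH$.
\end{lemma}

\begin{proof}
Let $z=|\Lambda|^{-1/2}g=z_++z_-$. Up to forcing terms bounded by $|F_1|_\HH$,
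\[
\ii\e^2\dot z_+=Pz_++Qz_-,\qquad \ii\e^2\dot z_-=-Q^*z_+-Rz_- .
\]
Evaluate $Y$ at $X(t)$, and put
\[
v=z_--Yz_+,\qquad \tilde R=R+YQ,\qquad\Gamma=I-YY^*,\qquad \mathcal E=Q^*+\tilde RY+YP+\ii\e^2\dot Y .
\]
Lemma \ref{lemric} and the assumption on $\dot X$ give $\|\mathcal E\|\le\tau^{-10}$ and $\|Y\|\le\frac12$. Direct computation gives
\[
\ii\e^2\dot v=-\tilde Rv-\mathcal Ez_++O(|F_1|_\HH),\qquad
\ii\e^2\dot\Gamma=-\tilde R\Gamma+\Gamma\tilde R^*+Y\mathcal E^*-\mathcal EY^* .
\]
Let $v'=\Gamma^{-1}v$ and $\mathcal I=(v,v')$. The operators $Y$ and $Y^*$ map into the domain of $\Lambda$, so $v$ and $v'=v+YY^*v'$ belong to this domain. In
\[
\dot{\mathcal I}=2\operatorname{Re}(\dot v,v')-(\dot\Gamma v',v'),
\]
each of the two terms contains $\e^{-2}(\ii(\tilde R\Gamma-\Gamma\tilde R^*)v',v')$, and these contributions cancel.

Since $g$ is real, $|z_+|_\HH=|z_-|_\HH$. Hence $\mathcal I$ is comparable to $|z|_\HH^2$, and
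\[
|\dot{\mathcal I}|\le C\e^{-2}\big(\tau^{-10}\mathcal I+|F_1|_\HH\,\mathcal I^{1/2}\big).
\]
Gronwall's lemma gives $|z|_\HH\le C\e^{-2}T\sup|F_1|_\HH$.

It remains to recover half a derivative. Since $[\Lambda,\A]=[\Lambda,\B]$, and $|\Lambda|[\Lambda,\B]$ is bounded by (R2) and (R3),
\[
\e^2\frac d{dt}|g|_\HH^2\le|([\Lambda,\B]g,g)|+2|F_1|_\HH|g|_\HH\le C\big(|z|_\HH+|F_1|_\HH\big)|g|_\HH .
\]
One more integration in time proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\begin{proof}
Part (i) follows from $\Xi_i=X_i+\e b_i^{-1/2}(y+\OO(\e))$, and part (ii) is contained in Lemma \ref{lemV}. We prove (iii).

In the moving coordinates write $q=\xi+\eta$ and $\dot X=V(X)+u$. With $X(0)=X^0$, we have $\|\eta(0)\|_{H^3}\le\delta$ and $\supp q_i(0)\subset B_{1.6}$. We determine $X(t)$ by requiring that
\begin{equation}\label{orth}
\la a_\alpha(X(t)),\eta(t)\ra\ \text{ be constant in time for every }\alpha .
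\end{equation}
These constants are at most $\delta$ in size. By Lemma \ref{lemid}, the Jacobian matrix of this condition is $\Sigma(\xi)+J(\eta)$. It is invertible as long as $X\in\U$ and
\begin{equation}\label{boot}
\supp q_i\subset\bar B_2,\qquad\|\eta\|_{H^3}\le\tau^{-10}.
\end{equation}
The implicit function theorem therefore gives a $C^1$ curve, which can be continued as long as these conditions hold. It suffices to assume them on $[0,t_1]$, with $t_1\le T$, and to improve \eqref{boot}. Put
\[
\bar\eta=\sup_{[0,t_1]}\|\eta\|_{L^2},\qquad\bar u=\sup_{[0,t_1]}|u|,\qquad\omega=\delta+\tau^{-10}\bar\eta .
\]
By \eqref{eqq} and \eqref{Omt},
\begin{equation}\label{eqeta}
\e^2\partial_t\eta+s\partial_\theta(\tilde\Omega\eta-wK\eta)=F:=F'+u^\alpha\{a_\alpha,\xi\},
\end{equation}
where $F'=-\{f,q\}-\{K\eta-u^\alpha a_\alpha,\eta\}$. Since $\|\nabla\eta\|_{L^\infty}\le C\tau^{-10}$,
\[
\|F'\|_{L^2}\le\lambda^C(\omega+\tau^{-10}\bar u).
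\]

\emph{Step 1: the velocity of the centers.} The bracket $\{a_\alpha,\xi\}$ has zero angular mean. Averaging \eqref{eqeta} over circles, we see that the radial part of $\eta$ satisfies
\begin{equation}\label{etarad}
\|\eta^{\rm rad}\|_{L^2}\le\tau(\omega+\tau^{-10}\bar u).
\end{equation}
By \eqref{mom} and \eqref{orth},
\[
\big(\Sigma_{\alpha\beta}(\xi)+J_{\alpha\beta}(\eta)\big)\dot X^\beta=\partial_\alpha H(X,\xi)+\la\partial_\alpha(K\xi),\eta\ra+\partial_\alpha H(X,\eta).
\]
Insert $K\xi=\bar h+f+V^\beta a_\beta$ and use \eqref{hamV}. This gives
\begin{align*}
\big(\Sigma_{\alpha\beta}(\xi)+J_{\alpha\beta}(\eta)\big)u^\beta={}&\la\partial_\alpha\bar h+\partial_\alpha f,\eta\ra+\partial_\alpha V^\beta\la a_\beta,\eta\ra+\partial_\alpha H(X,\eta)\\
&+V^\beta\big\la\partial_\alpha a_\beta-\partial_\beta a_\alpha-\e^{-2}\{a_\alpha,a_\beta\},\eta\big\ra+O(\lambda^C\delta/\e).
\end{align*}
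The function $\partial_\alpha\bar h$ is radial. By \eqref{flat}, the function paired with $\eta$ in the second line is constant in $y$. Both terms therefore see only $\eta^{\rm rad}$. The other terms are bounded by $\lambda^C(\delta/\e+\bar\eta^2)$. With \eqref{etarad} we get $\bar u\le\e^{-1}\tau(\omega+\tau^{-10}\bar u)$. Hence
\begin{equation}\label{ubar}
\bar u\le\tau^2\omega\le\tau^{-10},\qquad\|F\|_{L^2}\le\tau^3\omega .
\end{equation}

\emph{Step 2: the $L^2$ norm.} Define $\eta^\flat$ and $g$ on $B_3$ by
\begin{align*}
\e^2\partial_t\eta^\flat+s\tilde\Omega\partial_\theta\eta^\flat&=F,&\eta^\flat(0)&=\eta(0),\\
\e^2\partial_tg+s\tilde\Omega\partial_\theta g&=s\partial_\theta K\eta,&g(0)&=0 .
\end{align*}
Then $g$ has zero angular mean, and $\eta=\eta^\flat+wg$ by \eqref{eqeta}. Transport along circles preserves the $L^2$ norm, so $\|\eta^\flat\|_{L^2}\le\tau^4\omega$. By \eqref{defA}, $g$ solves the equation of Lemma \ref{lemlin} with
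\[
F_1=s\partial_\theta\Big(K\eta^\flat+\e^{-1}\sum_\alpha\hat a_\alpha\la a_\alpha,\eta-\eta^\flat\ra\Big).
\]
By \eqref{orth}, $|F_1|_\HH\le\tau^5\omega$. Lemma \ref{lemlin} gives $|g|_\HH\le\tau^7\omega$. Since $w$ is bounded,
\[
\bar\eta\le\tau^8\omega=\tau^8\delta+\tau^{-2}\bar\eta .
\]
Thus $\bar\eta\le\tau^{-90}$, and $\bar u\le\tau^{-90}$ by \eqref{ubar}.

\emph{Step 3: the support and the $H^3$ norm.} Interpolation with \eqref{boot} gives $\|\eta\|_{H^2}\le\tau^{-30}$. Each $(K\eta)_i$ solves a uniformly elliptic equation with right-hand side $\eta_i$, whose coefficients are bounded in $C^4$. By interior estimates,
\[
p:=h-\bar h=f+K\eta-u^\alpha a_\alpha\qquad\text{satisfies}\qquad\|p\|_{H^4(B_3)}\le\tau^{-29}.
\]
The radial speed of a particle is at most $\e^{-2}|\nabla p|$, so $\supp q_i\subset B_{1.7}$.

Let $\Phi_t$ be the flow of $\e^{-2}s\tilde\Omega\,\partial_\theta$. It rotates each circle about the origin, so it preserves area and leaves $\xi$ invariant. For $1\le l\le4$, the derivatives of order $l$ of $\Phi_t^{\pm1}$ are at most $\tau^l$. The function $\tilde\eta=\eta\circ\Phi_t$ solves
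\[
\e^2\partial_t\tilde\eta+\{p\circ\Phi_t,\xi+\tilde\eta\}=0,\qquad\|p\circ\Phi_t\|_{H^4(B_3)}\le C\tau^{-25}.
\]
The usual energy estimate for transport by a divergence-free $H^3$ field gives
\[
\e^2\frac d{dt}\|\tilde\eta\|_{H^3}\le C\tau^{-25}(1+\|\tilde\eta\|_{H^3}).
\]
Hence $\|\tilde\eta\|_{H^3}\le\tau^{-24}$ and $\|\eta\|_{H^3}\le C\tau^{-21}$. This improves \eqref{boot}.

Consequently $X$ is a track of horizon $T$, and \eqref{boot} and \eqref{ubar} hold along it. Returning to the variable $x$ costs a factor $C\e^{-3}$ in the $C^1$ norm, which gives the displayed bounds in (iii). Finally, $E(\zeta)=H(X,\xi+\eta)=W_\e(X)+O(\lambda^C\e)$, and $E$ is conserved.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
The data are now too rough for the corrected coordinates to be of use, and we rely on the energy of each core. Put $\rho=\e^{\gamma_2}$, so that $\e\le\rho^4$ and $\rho T=\e^{\gamma_2-\gamma_1}$. We keep $\lambda=\e^{-\sigma}$ and take $c=\sigma/4$. We choose $\sigma$ so small that each $\lambda^C$ below is at most $\e^{-(\gamma_2-\gamma_1)/10}$. Only boundedly many derivatives are needed, and $O(\cdot)$ denotes a pointwise bound.

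\subsection{Choice of the centers}
Take $S_i=\id$, and use the unscaled variable $z=\e y$. Let
\[
d\mu_i=\zeta_i(t,\Psi_{X_i}(z))\,dz,\qquad G_{ij}(z,z')=G(\Psi_{X_i}(z),\Psi_{X_j}(z')).
\]
Lemma \ref{lemid} holds in the variable $z$, with $\e$ replaced by $1$ and $q$ by $\mu$. Particles move by $\dot z=\nabla^\perp h_i$, and for a test function $F$ we write $\la F,\dot\mu_i\ra=\int\{h_i,F\}\,d\mu_i$. The function $a_{(i,l)}$ equals $b_i^{1/2}(z^\perp)_l+O(|z|^2)$ on the $i$-th chart, and it vanishes on the other charts.

The density of $\mu_i$ is at most $C_0\e^{-2}$. So for $z\in\bar B_\rho$ and measurable $E\subset\bar B_\rho$,
\begin{equation}\label{rearr}
\int_E\big|\ln|z-z'|\big|\,d|\mu_i|(z')\le CL\big(|\mu_i|(E)+\e^2\big),\qquad
\int_E\frac{d|\mu_i|(z')}{|z-z'|}\le\frac C\e|\mu_i|(E)^{1/2}.
\end{equation}
The second bound also justifies differentiating the double integrals below along the flow.

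The computation in Lemma \ref{lemexp} gives
\begin{equation}\label{Gij}
G_{ij}=\mathbf 1_{i=j}\frac{b_i}{2\pi}\ln\frac\e{|z-z'|}+c_{ij}+p_{ij}.
\end{equation}
Here $p_{ii}=p_i'(X,z,z')\ln|z-z'|+p_i''(X,z,z',\arg(z-z'))$. The functions $p_i'$, $p_i''$, and $p_{ij}$ for $i\ne j$, are smooth and vanish at $z=z'=0$. The derivatives of $p_i'$ and $p_i''$ are bounded, and those of $p_{ij}$ are $O(\lambda^C)$. In particular, $k(z,z')=\nabla_z^\perp G_{ii}(z,z')$ satisfies
\begin{equation}\label{kbounds}
|k|\le\frac C{|z-z'|},\qquad|\nabla_{z'}k|\le\frac C{|z-z'|^2},\qquad|k(z,z')+k(z',z)|\le C\big|\ln|z-z'|\big| .
\end{equation}

We define $X(t)$ by
\begin{equation}\label{center}
\la a_\alpha,\mu\ra=0\qquad\text{for all }\alpha .
\end{equation}
At $t=0$ and $X=X^0$ the left-hand side is $O(\e)$. Its Jacobian matrix is
\begin{equation}\label{Jmu}
J(\mu)=J^0+O\Big(\e+\sum_i\int|z|\,d|\mu_i|\Big).
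\end{equation}
Hence \eqref{center} has a solution $X(0)=X^0+O(\e)$. It continues as a $C^1$ curve as long as $X\in\U$ and the supports remain in $\bar B_\rho$.

Let $q_i(t,y)=\e^2\zeta_i(t,\Psi_{X_i}(\e y))$ and $e_i(t)=e(q_i(t))$. The functions $q_i(t)$ are rearrangements of $q_i(0)$. Moreover, $q_i(0)$ is the composition of $\xi_i$ with a map whose derivative is $I+O(\e)$. So passing from $\xi_i$ to $q_i(0)$ changes $\kappa_i$, $e(\xi_i)$ and $e(|\xi_i|^*)$ by $O(\e)$. It changes $W_\e$ and $U_\e$ by $O(\lambda^C\e)=o(\rho^3)$. We may therefore define $\kappa_i$, $W_\e$ and $U_\e$ using $q_i(0)$, and we have $e(|q_i|^*)-e_i(0)\le2\rho^3$.

In the next three lemmas we assume that on $[0,t_1]$, with $t_1\le T$,
\begin{equation}\label{boot2}
X(t)\in\U,\qquad\supp\mu_i\subset\bar B_\rho,\qquad|e_i(t)-e_i(0)|\le\rho^3 .
\end{equation}

\subsection{Limiting behavior}
We begin with the concentration of the circulation.

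\begin{lemma}\label{lemfirst}
$\int|z|\,d|\mu_i|\le C\rho^4$.
\end{lemma}

\begin{proof}
Write $q=|q_i|$. Then
\[
3\rho^3\ge e(q^*)-e(q)=\frac1{4\pi}\int_0^\infty\frac{dr}r\iint_{|y-y'|>r}\big(q(y)q(y')-q^*(y)q^*(y')\big)\,dy\,dy' .
\]
The inner integral is nonnegative by Riesz's rearrangement inequality \cite[Theorem 3.7]{LL}. For $r\ge4$ the term with $q^*$ vanishes. Hence $\iint_{|y-y'|>8}q(y)q(y')\le C\rho^3$. So there is $z_0\in\bar B_\rho$ such that $|\mu_i|$ gives mass at most $C\rho^3$ to the set $|z-z_0|>8\e$. By \eqref{center},
\[
|a_{(i,l)}(z_0)|\le C(\e+\rho^3\cdot\rho)\qquad(l=1,2).
\]
Thus $|z_0|\le C\rho^4$, and the lemma follows.
\end{proof}

Next we show that the energy of each core is almost conserved, and we derive the law of motion.

\begin{lemma}\label{lemcore}
$|e_i(t)-e_i(0)|+|\dot X-U_\e(X)|+|W_\e(X(t))-W_\e(X^0)|\le\lambda^C\rho^4T=o(\rho^3)$.
\end{lemma}

\begin{proof}
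By Lemma \ref{lemfirst} and \eqref{rearr},
\begin{equation}\label{psmall}
\iint\big(|p_{ij}|+|\partial_Xp_{ij}|\big)\,d|\mu_i|\,d|\mu_j|\le\lambda^C\rho^4 .
\end{equation}
So \eqref{Gij} gives
\[
H(X,\mu)=W_\e(X)+\sum_ib_i\big(e_i(t)-e_i(0)\big)+O(\lambda^C\rho^4),
\]
and this relation may be differentiated once in $X$ at fixed $\mu$. By \eqref{mom} and \eqref{center}, $J(\mu)\dot X=\nabla_XH$. With \eqref{Jmu} we get $|\dot X|\le\lambda^C$ and
\[
|\dot X-U_\e(X)|\le\lambda^C\Big(\rho^4+\sum_i|e_i(t)-e_i(0)|\Big).
\]
Since $H$ is conserved, it only remains to estimate $e_i(t)-e_i(0)$.

Symmetrizing the self-interaction and using \eqref{kbounds} and \eqref{rearr}, we find for every test function $F$ that
\begin{equation}\label{weak}
|\la F,\dot\mu_j\ra|\le\lambda^C\|F\|_{C^2(\bar B_\rho)} .
\end{equation}
We now use the identity $\la h_i,\dot\mu_i\ra=\int\{h_i,h_i\}\,d\mu_i=0$. Constants do not contribute to it, so by \eqref{Gij} it reads
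\begin{equation}\label{ei}
b_i\dot e_i+\sum_j\Big\la\int p_{ij}(\cdot,z')\,d\mu_j(z'),\dot\mu_i\Big\ra=\dot X^\alpha\la a_{\alpha,i},\dot\mu_i\ra .
\end{equation}
By \eqref{center}, the right-hand side equals $-\dot X^\alpha\dot X^\beta\int\partial_\beta a_{\alpha,i}\,d\mu_i=O(\lambda^C\rho^4)$.

Put $\tilde p_{ii}=p_{ii}/2$, and $\tilde p_{ij}(z,z')=p_{ij}(z,z')-p_{ij}(0,z')$ for $j\ne i$. These kernels also satisfy \eqref{psmall}. Let
\[
\mathcal P_i=\sum_j\iint\tilde p_{ij}(z,z')\,d\mu_i(z)\,d\mu_j(z')=O(\lambda^C\rho^4).
\]
The sum in \eqref{ei} differs from $\dot{\mathcal P}_i$ by two kinds of terms. Those in which the derivative falls on $X$ are $O(\lambda^C\rho^4)$ by \eqref{psmall}. Those in which it falls on $\mu_j$, $j\ne i$, are $O(\lambda^C\rho^4)$ by \eqref{weak}, because $\int\tilde p_{ij}(z,\cdot)\,d\mu_i(z)$ has $C^2$ norm $O(\lambda^C\rho^4)$. Therefore
\[
\frac d{dt}\big(e_i+\mathcal P_i/b_i\big)=O(\lambda^C\rho^4),
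\]
and we integrate in time.
\end{proof}

Finally we confine the support.

\begin{lemma}\label{lemsupp}
$\supp\mu_i\subset B_{\rho/2}$.
\end{lemma}

\begin{proof}
Consider the stream function of point vortices in the moving frame,
\[
h^*(X,z)=\sum_j\kappa_jG_{ij}(z,0)-U_\e^\alpha a_{\alpha,i}(z).
\]
By \eqref{Gij}, up to a function of $X$ it equals $-\frac{\kappa_ib_i}{2\pi}(\ln|z|+\vartheta)$, where
\[
|\nabla_z^l\vartheta|+|\nabla_z^l\partial_X\vartheta|\le\lambda^C|z|^{1-l}\big|\ln|z|\big|\qquad(0\le l\le2).
\]
Let $d=|z|e^{\vartheta}$. Then $\{h^*,d\}=0$, and on $\bar B_\rho$ we have
\[
d=(1+o(1))|z|,\qquad|\nabla d|\le C,\qquad|\nabla^2d|\le C/|z|,\qquad|\partial_Xd|\le\lambda^C\rho^2 .
\]
By Lemmas \ref{lemfirst} and \ref{lemcore}, the other vortices and the frame contribute $O(\lambda^C\rho^3)$ to $\nabla(h_i-h^*)$. Hence, along a particle path,
\begin{equation}\label{ddot}
\dot d=\nabla d(z)\cdot\int\big(k(z,z')-k(z,0)\big)\,d\mu_i(z')+O(\lambda^C\rho^2).
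\end{equation}

Fix an integer $n\ge4$, on which constants may now depend, and let $I_n=\int d^n\,d|\mu_i|$. After symmetrization, the integral term in \eqref{ddot} contributes to $\dot I_n$ through the kernel
\[
\mathsf N(z,z')=\big(k(z,z')-k(z,0)\big)\cdot\nabla d^n(z)+\big(k(z',z)-k(z',0)\big)\cdot\nabla d^n(z').
\]
By symmetry we may assume $|z'|\le|z|$. If $|z'|\le|z|/2$, the first two bounds in \eqref{kbounds} give $|\mathsf N|\le C|z'||z|^{n-3}$. If $|z'|>|z|/2$, we write the singular part of $\mathsf N$ as
\[
k(z,z')\cdot\big(\nabla d^n(z)-\nabla d^n(z')\big)+\big(k(z,z')+k(z',z)\big)\cdot\nabla d^n(z'),
\]
and get $|\mathsf N|\le C|z'||z|^{n-3}+C|z|^{n-1}|\ln|z-z'||$. By \eqref{rearr} and Lemma \ref{lemfirst}, the integral of this logarithm over $|z'|>|z|/2$ is at most $CL\rho^4/|z|$. Altogether,
\[
\dot I_n\le C\lambda^C\big(\rho^4I_{n-3}+\rho^2I_{n-1}\big)\le C\lambda^C\rho^4I_n^{1-3/n}.
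\]
It follows that
\[
I_n^{3/n}\le C(\e^3+\lambda^C\rho^4T)\le\rho^3\e^{(\gamma_2-\gamma_1)/2}.
\]
For $n$ large in terms of $\gamma_2-\gamma_1$, Chebyshev's inequality gives $|\mu_i|(\{|z'|>\rho/16\})\le\e^6$.

Now consider a particle with $|z|\ge\rho/8$. In the integral in \eqref{ddot}, the region $|z'|\le\rho/16$ contributes at most $C\rho^{-2}\rho^4$, by \eqref{kbounds} and Lemma \ref{lemfirst}. The rest contributes at most $C\e^2$, by \eqref{rearr}. Thus $|\dot d|\le\lambda^C\rho^2$. All particles start in $B_{C\e}$, and $\lambda^C\rho^2T=o(\rho)$. So none of them can travel from $|z|=\rho/8$ to $|z|=\rho/3$ before time $T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\begin{proof}
Lemmas \ref{lemcore} and \ref{lemsupp} improve the last two conditions in \eqref{boot2}. By continuity, these conditions hold until time $T$ or until $X$ reaches $\partial\U$. Part (i) then follows from Lemmas \ref{lemfirst} and \ref{lemsupp}, and part (ii) from Lemma \ref{lemcore}.
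\end{proof}

\section{Proofs of Theorems \ref{thm3} and \ref{thm4}}
In both Theorems \ref{thm1} and \ref{thm2}, the quantities $W_\e(X(t))-W_\e(X^0)$ and $\dot X-U_\e(X)$ are bounded by a positive power of $\e$. So is the first moment of each vortex about its center. These are the only facts about the tracks that we use.

\subsection{Proof of Theorem \ref{thm3}}
\begin{proof}
In case (a), $\mathcal C$ is a compact component of a closed subset of $D^N$. It therefore has arbitrarily small compact neighborhoods $\mathcal V$, free of collisions, whose boundary does not meet the level set. Choose $D_0$ with $\mathcal V\subset D_0^N$. On $\mathcal V$,
\[
W_\e=\frac L{4\pi}\sum_i\kappa_i^2b(X_i)+O(1).
\]
Hence $\sum\kappa_i^2b(X_i(t))$ varies by $O(1/L)$ while $X(t)\in\mathcal V$. For small $\e$ the track cannot reach $\partial\mathcal V$.

In case (b), $W_\e$ differs by a constant from a function $W$ that does not depend on $\e$. We have $G\ge0$, and $G\to+\infty$ at interior collisions. The function $B(x,x)$ is bounded above and tends to $-\infty$ at $\partial D$. So $W\to-\infty$ at the boundary of the configuration space. The track stays in the compact set $\{W\ge W(X^0)-1\}$.
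\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
\begin{proof}
Let $\kappa=\kappa_1=\kappa_2$, $Z=L^{1/2}(X_1-X_2)$, and
\[
\mathcal F(Z)=\frac{Z_1^2}8+\ln|Z| .
\]
We work on the time interval on which $Z$ stays in the compact set $\{|\mathcal F-\mathcal F(Z^0)|\le1\}$. Conservation of the impulse $\int x_1^2\zeta\,d\nu$ gives $b_1^2+b_2^2=2+O(L^{-2})$. Since $b_1-b_2=L^{-1/2}Z_1$,
\[
b_i=1+O(L^{-1/2}),\qquad b_1+b_2=2-\frac{Z_1^2}{4L}+O(L^{-2}).
\]
Insert this in \eqref{W}, and use \eqref{green} and the invariance under translations in $x_2$. For a constant $C_\e$, we obtain
\[
W_\e(X)=C_\e-\frac{\kappa^2}{2\pi}\mathcal F(Z)+o(1).
\]
Thus $\mathcal F(Z(t))=\mathcal F(Z^0)+o(1)$. So $Z$ never leaves the compact set, and the track is complete. In the same way, \eqref{law} gives
\[
\dot Z=-\frac{\kappa L}\pi\big(\nabla^\perp\mathcal F(Z)+o(1)\big).
\]
The angular velocity of $Z$ is therefore
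\[
\frac{\kappa L}{\pi|Z|^2}\Big(1+\frac{Z_1^2}4+o(1)\Big),
\]
which is bounded below by a positive multiple of $L$.
\end{proof}

\end{document}
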